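\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sph}{\mathbb S}

\begin{document}

\title[Four-manifolds with positive scalar curvature]{Decomposition and sphere theorems for four-manifolds with positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed oriented $4$-manifold $M$ with positive scalar curvature is obtained by $0$- and $1$-surgeries from closed orbifolds with positive scalar curvature whose fundamental groups have finite image in $\pi_1(M)$. After connected sum with copies of $\Sph^2\times\Sph^2$, the orbifolds can be chosen with finite fundamental groups. This answers a question of Bamler, Li and Mantoulidis up to stabilization. As an application we obtain a sphere theorem: unless $\pi_1(M)$ is virtually free, $M$ contains a smoothly embedded, homotopically essential $2$-sphere with trivial normal bundle.
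\end{abstract}
\maketitle

\section{Introduction}

Which closed manifolds admit positive scalar curvature (PSC)? In dimension three, the oriented ones are those obtained from spherical space forms by $0$-surgeries. This classification has two parts. The prime decomposition, the sphere theorem and the work of Schoen--Yau and Gromov--Lawson (see \cite{GL83}) reduce it to finite fundamental groups, and that case is settled by Perelman \cite{Per02,Per03}.

This paper concerns the first part in dimension four. Here surgeries along circles also preserve PSC \cite{GL80,SY79}, so every finitely presented group occurs. Bamler--Li--Mantoulidis \cite{BLM23} observed that orbifolds must be allowed as building blocks, and asked the following.

\begin{question}\label{Q}
Is every closed oriented PSC $4$-manifold obtained by $0$- and $1$-surgeries from closed oriented PSC orbifolds with isolated singularities and finite orbifold fundamental groups?
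\end{question}

The method of \cite{BLM23} cuts along homologically non-trivial hypersurfaces, so it gives no information when $b_1(M)=0$. For general fundamental groups, earlier results are of a homotopical or coarse nature. Chodosh--Li \cite{CL24} excluded aspherical manifolds (see also \cite{Gro20}), and Chodosh--Li--Liokumovich \cite{CLL23} showed that $\pi_1(M)$ is virtually free if $\pi_2(M)=0$. Gromov's $\mathbb Q$-homology vanishing conjecture \cite{Gro23}, whose four-dimensional case would follow from a positive answer to Question \ref{Q}, was proved for maps into aspherical $5$-manifolds by He--Zhu \cite{HZ23}. It has recently been proved in all dimensions by OpenAI \cite{OAI26a}, as has the Urysohn width conjecture \cite{OAI26b}. These results do not decompose $M$ itself.

\begin{definition}
An \emph{orbifold} here is closed, oriented and four-dimensional, with isolated singularities. Its group $\pi_1^{orb}$ is the fundamental group of the regular part. A \emph{$0$-surgery} removes two balls $D^4/G$, with $G$ possibly trivial, and glues the boundaries by an orientation-reversing isometry. A \emph{$1$-surgery} replaces $\Sph^1\times D^3$ in the regular part by $D^2\times \Sph^2$. If a connected manifold $M$ is obtained from connected orbifolds $\mathcal O_1,\dots,\mathcal O_l$ by such surgeries, then pushing loops off the surgery regions defines homomorphisms $\pi_1^{orb}(\mathcal O_a)\to\pi_1(M)$.
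\end{definition}

Our main theorem is the following.

\begin{theorem}\label{Thm: main}
Let $M$ be a closed connected oriented PSC $4$-manifold. Then $M$ is obtained, by $0$-surgeries followed by $1$-surgeries, from connected PSC orbifolds $\mathcal O_1,\dots,\mathcal O_l$ such that every $\pi_1^{orb}(\mathcal O_a)\to\pi_1(M)$ has finite image.
\end{theorem}

In particular, Question \ref{Q} has a positive answer after stabilization.

\begin{corollary}\label{Cor: stable}
For $M$ as above and some $k\geq0$, the manifold $M\#k(\Sph^2\times\Sph^2)$ is obtained by $0$- and $1$-surgeries from PSC orbifolds whose orbifold fundamental groups are finite and inject into $\pi_1(M)$.
\end{corollary}

We also obtain the following \emph{sphere theorem}, which needs no stabilization.

\begin{theorem}\label{Thm: sphere}
Every closed connected oriented PSC $4$-manifold $M$ contains disjoint smoothly embedded $2$-spheres $S_1,\dots,S_r$ with trivial normal bundles such that $\pi_1(M\setminus\bigcup S_i)\to\pi_1(M)$ factors through a virtually free group. Moreover:
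\begin{enumerate}
\item if $\pi_1(M)$ is not virtually free, then some $S_i$ has infinite order in $\pi_2(M)$;
\item if $\pi_1(M)$ is torsion-free, then every class pulled back from $H^2(\pi_1(M);\mathbb Z)$ is Poincar\'e dual to a smoothly embedded sphere with trivial normal bundle.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{Thm: main} does not control the kernels of the homomorphisms, so Question \ref{Q} remains open without stabilization. One may try to cut the pieces again, but we cannot show that this terminates. The same difficulty arises for $b_1$, since one round of cutting along $\Sph^2\times\Sph^1$ turns $\Sph^2\times\mathbb T^2$ into $\Sph^3\times\Sph^1$. We do not use the decomposition with $b_1=0$ stated in \cite{BLM23}.
\end{remark}

The proof first stretches $M$ until it carries an arbitrarily slowly varying partition of unity whose supports have finite $\pi_1$-image. The idea of stretching by graphs, with the loss of weighted scalar curvature paid for by the decrease of a trace, is taken from \cite{OAI26b}, and so is the use of cut-off functions with a positive floor. There the stretchings are performed one after another, which on the universal cover destroys the deck symmetry. We perform them simultaneously on $M$, using a controlled flow with a small Ricci flow term as viscosity. We then find the spheres and hypersurfaces inside long necks, produced by the blow-up of Jang-type graphs as in \cite{SY81}. The cutting and capping follow the scheme of \cite{BLM23,LM23}. No result of \cite{OAI26a,OAI26b} is used.

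\section{The proof}

Let $(Y,g)$ be a closed Riemannian manifold with scalar curvature $R_g$. For a continuous function $V$, let $\lambda(g,V)$ be the lowest eigenvalue of $-4\Delta+R_g-V$, and put $\lambda(g)=\lambda(g,0)$. For a measure $m=e^{-f}dv_g$ we write
\[
R_{g,m}=R_g+2\Delta f-|df|^2,\qquad \Ric_m=\Ric+\nabla^2f,\qquad \Div_mX=\Div X-X(f).
\]
The form $\mathcal Q(\phi)=\int(4|d\phi|^2+R_g\phi^2)\,dv_g$ satisfies
\[
\mathcal Q(\psi e^{-f/2})=\int(4|d\psi|^2+R_{g,m}\psi^2)\,dm.
\]
So for smooth $V$ we have $\lambda(g,V)\geq c$ if and only if $R_{g,m}\geq V+c$ for some smooth $m$. We glue lower bounds for $\lambda$ with the formula
\begin{equation}\label{Eq: IMS}
\mathcal Q(\phi)=\sum_i\mathcal Q(\chi_i\phi)-4\int\sum_i|d\chi_i|^2\phi^2\,dv_g\qquad\text{when }\sum_i\chi_i^2=1.
\end{equation}

\subsection{Graphs and necks}

We begin with a lemma on graphs, proved in Appendix \ref{App}.

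\begin{lemma}\label{Lem: graph}
Let $m$, $y$ and $\chi>0$ be smooth on $(Y,g)$, and let $F\in C^\infty(\mathbb R)$ satisfy $F(0)=0$ and $F'>0$. The equation
\begin{equation}\label{Eq: graph}
\Div_mX=F(v-y),\qquad X=\frac{\chi\nabla v}{\sqrt{1+\chi^2|dv|^2}},
\end{equation}
has a unique smooth solution. It depends smoothly on $y$, and $\min y\leq v\leq\max y$. The metric $g'=g+\chi^2dv^2$ satisfies $|dv|_{g'}\leq1/\chi$ and
\begin{equation}\label{Eq: gain}
R_{g',m}\geq R_{g,m}+F^2+2F'\,X(v-y)-|X|^2|d\log\chi|^2 ,
\end{equation}
where $F$ and $F'$ are evaluated at $v-y$.
\end{lemma}

\begin{lemma}\label{Lem: flatten}
Given $(Y,g,m)$ and $K>0$, one can choose $F$ with the following property. If $|dy|\leq K$ and $\chi=\ell$ is any positive constant, then
\[
|v-y|\leq\tfrac13\qquad\text{and}\qquad R_{g',m}\geq R_{g,m}-16\pi^2K|dy|.
\]
\end{lemma}

\begin{proof}
Take $F$ odd with $0<F'\leq8\pi^2K+F^2/2K$. Since $4\pi K\tan(2\pi t)$ gives equality, $F(1/4)$ can be made as large as we wish. The curvature bound follows from \eqref{Eq: gain}, because $X(v)\geq0$ and $|X|\leq1$.

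Fix $r\leq1/(12K)$ smaller than the injectivity radius. On a ball $B_r(x)$ put
\[
\bar v=y(x)+\tfrac13+\ell^{-1}\big(r-\sqrt{r^2-d^2}\big),\qquad d=\dist(x,\cdot).
\]
Its vector field in \eqref{Eq: graph} is $\nabla d^2/2r$, whose divergence is bounded independently of $x$ and $\ell$. Choose $F(1/4)$ larger than this bound. We have $\bar v-y\geq1/4$, and $\bar v$ has infinite outward slope on $\partial B_r(x)$. The maximum principle gives $v\leq\bar v$, so $v(x)\leq y(x)+1/3$. The lower bound is symmetric.
\end{proof}

Next we produce product necks.

\begin{lemma}\label{Lem: neck}
Let $2\leq\dim Y\leq4$ and $\lambda(g)\geq c$, and let $y:Y\to[0,1]$ be smooth with $|dy|\leq K$. Put $c'=c-16\pi^2K^2$. There is a closed two-sided hypersurface $\Sigma\subset\{0<y<1\}$, possibly empty, with $\lambda(g|_\Sigma)\geq c'$, such that for all $L,\delta>0$ the following hold.
\begin{enumerate}
\item There is a smooth path of metrics $g_s\geq g/2$, $s\in[0,1]$, starting at $g$, with $\lambda(g_s)\geq c'-\delta$.
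\item $(Y,g_1)$ contains an isometric copy of $(\Sigma,g|_\Sigma)\times[-L,L]$, in which each point $(x,z)$ lies within $g$-distance $\delta$ of $x$.
\item The complement of this neck is a disjoint union of open sets $Y_-\subset\{y<1\}$ and $Y_+\subset\{y>0\}$, with $Y_\pm$ attached along $\Sigma\times\{\pm L\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m$ with $R_{g,m}\geq c$, and let $v_\ell$ be given by Lemma \ref{Lem: flatten}. Replacing $y$ by $sy$ gives a path from $g$ to $g+\ell^2dv_\ell^2$, consisting of metrics $\geq g$ with $\lambda\geq c'$. Choose $t_\ell\in[0.45,0.55]$ such that the volume of $\{|v_\ell-t_\ell|\leq\ell^{-1/2}\}$ tends to zero as $\ell\to\infty$. The graph
\[
G_\ell=\{z=\ell(v_\ell-t_\ell)\}\subset Y\times\mathbb R
\]
has induced metric $g+\ell^2dv_\ell^2$.

The unit normal of $G_\ell$, extended by vertical translation, has uniformly bounded divergence. So the $G_\ell$ are uniformly almost minimizing boundaries. As the ambient dimension is at most five, a subsequence converges locally in $C^{1,\alpha}$, with multiplicity one, to an embedded boundary \cite[Appendix A]{Eic09}. The weighted mean curvature is $F(t_\ell+z/\ell-y)$, so the convergence is smooth. By the choice of $t_\ell$, the integral of the vertical component of the normal over $G_\ell\cap\{|z|\leq\sqrt\ell\}$ tends to zero. Hence the limit is a cylinder $\Sigma\times\mathbb R$. Transplanting test functions to $G_\ell$ gives $\lambda(g|_\Sigma)\geq c'$.

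We may assume that $L$ is large. For large $\ell$, the part $|z|\leq2L$ of $G_\ell$ is a small normal graph over the cylinder. Interpolate linearly, within $|z|\leq L+1$, to a metric which is the product on $|z|\leq L$. By \eqref{Eq: IMS}, this keeps $\lambda\geq c'-O(L^{-2})-o(1)$. The statements about $y$ follow from $|v_\ell-y|\leq1/3$.
\end{proof}

\subsection{Equivariant stretching}

From now on $M$ is as in Theorem \ref{Thm: main}. Let $\Gamma=\pi_1(M)$ and let $p:\tilde M\to M$ be the universal covering. An open subset of $M$ is called \emph{$\pi_1$-finite} if the fundamental group of each of its components has finite image in $\Gamma$. Our next goal is the following.

\begin{proposition}\label{Prop: stretch}
There are $\pi_1$-finite open sets $U_1,\dots,U_N\subset M$ with the following property. For every $\eps>0$ there are a metric $g$ with $\lambda(g)\geq1/2$ and an $\eps$-Lipschitz map $u=(u_1,\dots,u_N)$ from $(M,g)$ to the standard simplex such that $\{u_i>0\}\subset U_i$.
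\end{proposition}

Fix a metric $g_0$ with $R_{g_0}\geq4$. Fix coordinate balls $B_1,\dots,B_J$, compact sets $K_j\subset B_j$ covering $M$, and functions $\zeta_j\in C_c^\infty(B_j)$ equal to $1$ on $K_j$. Put $r_0=1/(2\max_j\sup|d\zeta_j|)$. We call a metric $g$ \emph{large} if
\[
\dist_g(K_j,M\setminus B_j)\geq r_0\qquad\text{for all }j.
\]
Let $D_0\subset\tilde M$ be compact with $p(D_0)=M$, and let $D$ be the union of the lifts of the $B_j$ that meet $D_0$. The letter $A$ denotes constants depending only on these choices.

For large $g$ we have $\dist_{g_0}\leq A(\dist_g+1)$ on $\tilde M$. So a set of $g$-diameter or $g_0$-diameter at most $r$, where $r\geq1$, meets each $\Gamma$-orbit in at most $e^{Ar}$ points.

Let $P$ be a parameter, always assumed sufficiently large in terms of $A$. Choose a smooth $\rho:\tilde M\to[0,1]$ equal to $1$ on $D$, supported in the $2P$-neighborhood of $D$, with $|d\rho|_{g_0}\leq1/P$. For a function $a$ on $\tilde M$, let $p_*a$ be its sum over the fibers of $p$.

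For a covector $\alpha$, a symmetric tensor $q\geq0$ and $\sigma>0$ we define
\[
E(\alpha,q,\sigma)=\max_{|X|_g\leq1}\big(\alpha(X)-q(X,X)-\sigma\big)_+,\qquad E^+(\alpha)=E(\alpha,32\sigma g,\sigma/2).
\]
Then
\begin{equation}\label{Eq: E}
|\alpha|\leq65\sigma+E(\alpha,q,\sigma)\ \text{ if }q\leq64\sigma g,\qquad E^+(\alpha)\leq|\alpha|\,1_{\{|\alpha|\geq8\sigma\}}.
\end{equation}

The next lemma says that either a function can be flattened, or one gains curvature by enlarging the metric. For $C^1$ data, integrals involving $\Ric_m$ are defined by one integration by parts.

\begin{lemma}\label{Lem: control}
Let $0<\sigma\leq1/P$, $\kappa=\sigma^{-1/2}$ and $\delta=\sigma^{1/8}$. On $M$, let $g$ be a large $C^1$ metric, $m$ a probability measure with positive $C^1$ density, and $q$ a continuous tensor with $0\leq q\leq64\sigma g$. Let $w\in C^1(\tilde M)$ satisfy $w\leq\rho+\delta$, and write $E=E(dw,q,\sigma)$. Then there are a smooth function $v$ on $\tilde M$ and a smooth symmetric tensor $h$ on $M$ with
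\[
0\leq v\leq\rho,\qquad v\geq w-5\delta,\qquad 0\leq h\leq e^{A/\sigma}g,
\]
\begin{equation}\label{Eq: control}
\int_{\tilde M}\big(E^+(dv)-7E\big)\,dm\leq\int_M\langle\kappa q-\Ric_m,h\rangle\,dm+\exp(-\sigma^{-6/5}).
\end{equation}
\end{lemma}

\begin{proof}
First suppose that the data are smooth. Let $\mathcal N\geq0$ be the negative part of the least eigenvalue of $\Ric_m-\kappa q$. Choose a smooth $\zeta:\tilde M\to[0,1]$ equal to $1$ on $\supp\rho$, with $|d\zeta|_g\leq\sigma$, whose support meets each orbit in at most $N_\sigma\leq e^{A/\sigma}$ points.

Embed a neighborhood of $\supp\zeta$ in a closed manifold $Y$ and extend $g,m,q,w$, keeping $0\leq q\leq64\sigma g$. By making $m$ decay quickly away from $\supp\zeta$, we arrange that $m(Y)\leq N_\sigma+1$ and that $I=\int_YE\,dm$ is as close as we wish to $\int_{\supp\zeta}E\,dm$. By Lemma \ref{Lem: graph} we can solve on $Y$
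\[
\Div_mX=\kappa(u-w),\qquad X=\frac{\nabla u}{\sqrt{\sigma^2+s^2}},\qquad s=|du|.
\]
We have $X(u)\geq(s-\sigma)_+$. Testing with $u-w$ and using \eqref{Eq: E} gives
\begin{equation}\label{Eq: L1}
\int_Ys\,dm\leq I+m(Y).
\end{equation}

\emph{Step 1. The function $u$ is close to $w$.} Put $\mu(r)=m(|u-w|>r)$ and $d=260\sigma/(\kappa\delta)$. Test with $\psi(u-w)$, where $\psi$ is odd, vanishes on $[0,r]$, is linear on $[r,r+d]$, and equals $1$ beyond. This gives $\kappa rd\,\mu(r+d)\leq65\sigma\mu(r)+I$. Hence
\[
65\sigma\mu(r+d)\leq\tfrac12\big(65\sigma\mu(r)+I\big)\qquad\text{for }r\geq\delta/2.
\]
We iterate this $k=\lfloor\delta/2d\rfloor=\lfloor\sigma^{-5/4}/520\rfloor$ times and use \eqref{Eq: E} to obtain
\begin{equation}\label{Eq: tail}
\int_{\{|u-w|>\delta\}}|dw|\,dm\leq2I+2^{-k}m(Y).
\end{equation}

\emph{Step 2. The function $u$ has small gradient.} The Bochner formula reads
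\[
\Div_m(\nabla_XX)=\tr(\nabla X\circ\nabla X)+\Ric_m(X,X)+\kappa X(u-w).
\]
The trace is nonnegative, because $\nabla X$ is the product of a positive definite matrix and $\nabla^2u$. Since $X(w)\leq q(X,X)+\sigma+E$, on $\supp\zeta$ we get
\begin{equation}\label{Eq: Bochner}
\Div_m(\nabla_XX)\geq\kappa(s-2\sigma-E)-\mathcal N.
\end{equation}
Where $s>0$ we have $\nabla_XX=B\nabla\log s$, with $B=|X|^2(\mathrm{Id}-X\otimes X)$, so that $0\leq B\leq\mathrm{Id}$. Let $\beta=\min\{1,(\zeta^2s/8\sigma)^k\}$. On $\{0<\beta<1\}$,
\[
-d\beta(\nabla_XX)=-k\beta\langle B\nabla\log s,\nabla\log s+2\nabla\log\zeta\rangle\leq k\beta|d\log\zeta|^2\leq\kappa\sigma\beta\zeta^{-2},
\]
because $k\sigma\leq\kappa$. Testing \eqref{Eq: Bochner} with $\beta$ therefore gives
\[
\int_{\{\zeta>0\}}\beta\,(s-3\sigma\zeta^{-2})\,dm\leq I+N_\sigma\int_M\mathcal N\,dm.
\]
The integrand is at least $\beta s/4$ where $\zeta^2s\geq4\sigma$, and at least $-2^{-k}s$ elsewhere. With \eqref{Eq: L1} we conclude
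\begin{equation}\label{Eq: steep}
\int_{\{\zeta=1,\ s\geq8\sigma\}}s\,dm\leq4I+4N_\sigma\int_M\mathcal N\,dm+2^{2-k}\big(I+m(Y)\big).
\end{equation}

\emph{Step 3. Choice of $v$ and $h$.} On $\supp\rho$ put
\[
v_0=\big(\operatorname{median}\{w-\delta,u,w+\delta\}-3\delta\big)_+ ,
\]
and extend by zero. Then $w-4\delta\leq v_0\leq(\rho-\delta)_+$. Almost everywhere $dv_0$ is $0$, or $du$, or $dw$, and the last case is needed only where $|u-w|>\delta$. By \eqref{Eq: E}, \eqref{Eq: tail} and \eqref{Eq: steep},
\[
\int_{\tilde M}E^+(dv_0)\,dm\leq7I+4N_\sigma\int_M\mathcal N\,dm+5\cdot2^{-k}(N_\sigma+1).
\]
The last term is less than $\frac14\exp(-\sigma^{-6/5})$. Let $v$ be a mollification of $v_0$. Let $h$ be a smooth approximation of $4N_\sigma$ times the projection onto the negative eigenspaces of $\Ric_m-\kappa q$. This gives \eqref{Eq: control} with half of the stated error.

\emph{Step 4. Non-smooth data.} Mollify $g,f,q,w$ by an operator $J_\epsilon$ built from convolutions in charts and a partition of unity. This preserves inequalities between symmetric tensors. The estimates above have room for the small changes in $w$ and in distances. In coordinates, $\Ric_m$ has the form $\partial(a(g)\partial U)+b(U,\partial U)$ with $U=(g,f)\in C^1$. So Friedrichs' commutator lemma gives
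\[
\Ric_{m_\epsilon}(g_\epsilon)-J_\epsilon\Ric_m\to0\quad\text{uniformly}
\]
(see \cite[Section 4]{Gra20}).

Let $v_\epsilon,h_\epsilon$ be obtained from the mollified data. The $h_\epsilon$ are uniformly bounded, and $\int|dv_\epsilon|$ is bounded by \eqref{Eq: L1}. View $h_\epsilon$ as a contravariant tensor density and apply the adjoint of $J_\epsilon$. This gives a $C^1$ tensor $h$ with $0\leq h\leq5N_\sigma g$ and
\[
\int_M\langle\kappa q-\Ric_m,h\rangle\,dm=\int_M\langle\kappa q_\epsilon-\Ric_{m_\epsilon}(g_\epsilon),h_\epsilon\rangle\,dm_\epsilon+o(1).
\]
For small $\epsilon$, the function $v_\epsilon$ and a $C^1$-close smoothing of $h$ satisfy \eqref{Eq: control}.
\end{proof}

Lemma \ref{Lem: control} bounds $h$ but not its derivatives. A small Ricci flow term allows us to follow such directions for a definite time.

\begin{lemma}\label{Lem: flow}
Put $H=\exp(P^{9/8})$. There are a large smooth metric $g$ and a smooth $w:\tilde M\to[0,1]$, equal to $1$ on $D$ and supported in $\supp\rho$, such that
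\[
\lambda(g,H\,p_*|dw|)\geq2.
\]
\end{lemma}

\begin{proof}
For $0\leq t\leq T=P^{8/7}$ put
\[
\sigma=e^{-t/2}/P,\qquad\kappa=\sigma^{-1/2},\qquad\delta=\sigma^{1/8},\qquad\Lambda=\exp(P^{7/6}-6t).
\]
Let $\Theta=2\Lambda(0)e^{A/\sigma(T)}$, with $A$ from Lemma \ref{Lem: control}. Starting from $(g,q,w,z_j)=(g_0,0,\rho,\zeta_j)$, we solve, up to diffeomorphisms,
\begin{equation}\label{Eq: system}
\begin{aligned}
\partial_tg&=-2\eta\Ric+h,\\
\partial_tq&=\eta(\Delta q-\Ric\circ q-q\circ\Ric)+32\sigma g-q,\\
\partial_tw&=\eta\Delta w+v-w,\qquad\qquad \partial_tz_j=\eta\Delta z_j .
\end{aligned}
\end{equation}
Here $w$ and $v$ are functions on $\tilde M$, and all other objects live on $M$.

Divide $[0,T]$ into finitely many intervals of length at most $\epsilon_0/(10\Theta)$, where $\epsilon_0$ is a small universal constant. On each interval we use the DeTurck gauge whose background $\bar g$ is the metric at the start of the interval. We choose the constant $\eta>0$ small in terms of the smooth data at that time. In this gauge the \emph{controls} $h,v$ are smooth in space and piecewise constant in time, with
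\begin{equation}\label{Eq: admissible}
0\leq h\leq\Theta\bar g,\qquad0\leq v\leq\rho.
\end{equation}
Steps 1--3 hold for all such controls, with constants independent of the controls.

\emph{Step 1. Existence and compactness.} While $k=g-\bar g$ satisfies $|k|\leq\epsilon_0$, we have
\[
\partial_tk=\eta\big(g^{ij}\bar\nabla_i\bar\nabla_jk+O(|\bar\nabla k|^2)+O(|\mathrm{Rm}_{\bar g}|)\big)+h
\]
with universal implied constants \cite{Shi89}. As in \cite{Sim02}, it follows that
\[
(\partial_t-\eta g^{ij}\bar\nabla_i\bar\nabla_j)|k|^2\leq C(\bar g)\eta+4\epsilon_0\Theta.
\]
So $|k|<\epsilon_0$ on the whole interval if $\eta$ is small.

We now use the space-time $L^7$ estimate for $\partial_t-\eta\bar\Delta$. Its leading constant is universal, as one sees by localizing in almost Euclidean charts. Together with $\|\bar\nabla k\|_{14}^2\leq c\|k\|_\infty\|\bar\nabla^2k\|_7$, it gives
\[
\eta\|\bar\nabla^2k\|_7\leq c\,\epsilon_0\,\eta\|\bar\nabla^2k\|_7+C(\bar g,\eta,\Theta)
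\]
with $c$ universal. For small $\epsilon_0$, the tensor $k$ is thus bounded in $W^{2,1}_7$, and hence in $C^{1+\alpha,(1+\alpha)/2}$ for some $\alpha>0$. By Schauder theory, the solution exists on the whole interval and is smooth in space.

In the DeTurck gauge, the operator $\Delta$ on functions becomes $g^{ij}\bar\nabla_i\bar\nabla_j$. The corresponding operator on $1$-forms sends $dy$ to $d(g^{ij}\bar\nabla_i\bar\nabla_jy)$. By the Leibniz rule, the equation for $q$ therefore contains no second derivatives of $g$. Linear theory now bounds $q$ and $w$ in $C^{1+\alpha,(1+\alpha)/2}$ as well.

Fix a proper function $r\geq0$ on $\tilde M$ with bounded first and second derivatives. Comparison gives $0\leq w\leq Ce^{-r}$. Hence $w$ and $dw$ tend to zero at infinity uniformly, and $E=E(dw,q,\sigma)$ is supported in a fixed compact set. It follows that the reachable states $(t,g,q,w)$ of the interval have compact closure $\mathcal K$ in the uniform $C^1$ topology, and that the trajectories are equicontinuous.

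\emph{Step 2. Preserved inequalities.} The tensor $64\sigma g-q$ satisfies the equation for $q$ with the source $32\sigma g$ replaced by $64\sigma h\geq0$. The tensor maximum principle gives $0\leq q\leq64\sigma g$. Since $h\geq0$, we have $(\partial_t-\eta\Delta)|dz_j|^2\leq0$.

In the DeTurck gauge, the scalar maximum principle shows that on one interval $z_j$ changes by $O(\eta)$ and $\sup(w-\rho)_+$ increases by $O(\eta)$. The number of intervals is fixed in advance. So we can choose the successive values of $\eta$ such that always $|z_j-\zeta_j|\leq1/4$ and $w\leq\rho+\delta(T)$. In particular $g$ stays large, and every state in $\mathcal K$ satisfies the hypotheses of Lemma \ref{Lem: control}. In the same way we arrange that, if $v\geq w-6\delta$ at all times, then
\begin{equation}\label{Eq: lower}
\rho-w\leq\tfrac1{20}+\int_0^T6\delta\,dt\leq\tfrac1{10}.
\end{equation}

\emph{Step 3. Evolution of the eigenvalue.} Put $V=\kappa\tr_gq+\Lambda\,p_*E$. From \eqref{Eq: system} and $\dot\kappa=\kappa/4$ we get
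\[
(\partial_t-\eta\Delta)(\kappa\tr_gq)\leq128\sigma^{1/2}-\kappa\langle q,h\rangle.
\]
We also have
\[
(\partial_t-\eta\Delta)E\leq E^+(dv)-E
\]
in the barrier sense, and hence in the sense of distributions. This is clear where $E=0$. Where $E>0$, take a maximizing vector $X$. Extend it in space by radial parallel transport, and to earlier times by $\partial_tX=\eta\Ric(X)$. Since $h\geq0$, it keeps $|X|\leq1$. The lower barrier $b=dw(X)-q(X,X)-\sigma$ then satisfies, at the given point,
\[
(\partial_t-\eta\Delta)b=dv(X)-32\sigma|X|^2-\sigma/2-b\leq E^+(dv)-E.
\]

The number $\lambda(g,V)$ is the minimum of $\int(R_{g,m}-V)\,dm$ over probability measures $m$. The minimizer is the square of the ground state times $dv_g$. Take it at a given time and evolve it backwards by the conjugate of $\partial_t-\eta\Delta$. Perelman's variation formula \cite[Section 1]{Per02} gives
\[
\frac d{dt}\int R_{g,m}\,dm=\int\big(2\eta|\Ric_m|^2-\langle\Ric_m,h\rangle\big)\,dm.
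\]
So the lower left Dini derivative of the continuous function $\lambda(g,V)$ is at least
\[
\mathcal D=\int_M\langle\kappa q-\Ric_m,h\rangle\,dm-\Lambda\int_{\tilde M}\big(E^+(dv)-7E\big)\,dm-128\sigma^{1/2}.
\]

\emph{Step 4. Choice of the controls.} On $\mathcal K$ the metrics are bounded in $C^{1,\alpha}$, so the eigenvalue equation has divergence form with H\"older coefficients and bounded potential. Its ground state is unique and positive, and depends continuously on the state in $C^1$ \cite[Chapter 8]{GT}. Thus $\mathcal D$ is continuous on $\mathcal K$ for each fixed control.

At a state in $\mathcal K$, apply Lemma \ref{Lem: control} and multiply the resulting $h$ by $\Lambda$. This gives a control satisfying \eqref{Eq: admissible}. Since $\Lambda\leq\exp(\sigma^{-7/6})$, it satisfies
\begin{equation}\label{Eq: good}
\mathcal D>-129\sigma^{1/2}\qquad\text{and}\qquad v\geq w-6\delta
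\end{equation}
on a neighborhood of that state. Finitely many such neighborhoods cover $\mathcal K$. By equicontinuity, we can keep \eqref{Eq: good} on the whole interval with finitely many switches. We then pass to the next interval.

Initially $V=0$. So at time $T$ we have $\lambda(g,V)\geq4-516P^{-1/2}\geq3$, and $|w-\rho|\leq1/10$ by Step 2 and \eqref{Eq: lower}. Let $\vartheta$ be smooth, with $0\leq\vartheta'\leq3$, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$. By \eqref{Eq: E},
\[
H\,p_*|d(\vartheta\circ w)|\leq195H\sigma(T)e^{AP}+3H\,p_*E\leq1+V.
\]
Hence $\vartheta\circ w$ is the desired function.
\end{proof}

It remains to convert this into a pointwise gradient bound.

\begin{proof}[Proof of Proposition \ref{Prop: stretch}]
Take $g,w$ from Lemma \ref{Lem: flow}, and a smooth measure $m$ with $R_{g,m}\geq\frac32+Hp_*|dw|$. Since $g$ is large, there are smooth $\psi_j,\xi_j:M\to[0,1]$ supported in $B_j$, with gradients bounded by a constant $A_0$ independent of $P$, such that $\sum\psi_j=1$ and $\xi_j=1$ on $\supp\psi_j$. Put $\kappa=H/2J$ and $\ell=\kappa/4A_0^2$.

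There are finitely many lifts $B$ of the balls $B_j$ on which $w$ is not constant. We treat them one after another, regarding $w|_B$ as a function on $B_j$. Choose a smooth $y:M\to[0,1]$ equal to $w|_B$ near $\supp\xi_j$. Apply Lemma \ref{Lem: graph} to the current metric, with $F(t)=\kappa t$ and $\chi=\ell\xi_j^2+\epsilon$, and call the solution $v_B$.

The metrics only increase, so $|d\log\chi|^2\leq\kappa/\chi$. Since $X(v_B)\geq|X|^2/\chi$, the increment in \eqref{Eq: gain} is at least
\[
\kappa^2(v_B-y)^2+\kappa\frac{|X|^2}\chi-2\kappa|X||dy|\ \geq\ \kappa^2(v_B-y)^2-\min\{2\kappa|dy|,\ \kappa\chi|dy|^2\}.
\]
The losses on the sets $\supp\xi_j$ add up to at most $Hp_*|dw|_g$. The losses elsewhere tend to zero with $\epsilon$. We obtain $g_1\geq g$ such that $R_1=R_{g_1,m}\geq1$ and
\[
|v_B-w|\leq\sqrt{R_1}/\kappa,\qquad|dv_B|_{g_1}\leq1/\ell\qquad\text{on }B\cap p^{-1}(\supp\psi_j).
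\]

For the other lifts put $v_B=w|_B$. Let $\psi_B$ be the lift of $\psi_j$ to $B$, and set $a=\sum_B\psi_Bv_B$ on $\tilde M$. Then $0\leq a\leq1$, we have $a=1$ on $D_0$, and $\supp a$ meets each orbit in at most $N\leq e^{AP}$ points. From $da=\sum\psi_Bdv_B+\sum(v_B-w)d\psi_B$ we get
\begin{equation}\label{Eq: pointwise}
|da|_{g_1}\leq A\min\{1,R_1/H\}.
\end{equation}

Let $a_i(x)$ be the $i$-th largest value of $a$ on $p^{-1}(x)$, so that $a_1=1$ and $a_{N+1}=0$. These are Lipschitz functions on $M$ satisfying \eqref{Eq: pointwise}. Put $U_i=\{a_i>a_{i+1}\}$. Loops in $U_i$ permute the $i$ points of the fiber with the largest values. Since $\Gamma$ acts freely on the fiber, $U_i$ is $\pi_1$-finite.

The sets $C_i=\{a_i-a_{i+1}\geq1/N\}$ cover $M$. Choose smooth $y_i:M\to[0,1]$, equal to $1$ on $C_i$ and supported in $U_i$, with $|dy_i|\leq AN\min\{1,R_1/H\}$. Apply Lemma \ref{Lem: flatten} successively to $y_1,\dots,y_N$, with an arbitrarily large constant $\ell'$. The total loss is at most $AN^3R_1/H$. Fix $P$ so large that this is at most $R_1/2$; this fixes $N$ and the $U_i$.

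The final metric has $\lambda\geq1/2$. The solutions $v_i$ satisfy $|dv_i|\leq1/\ell'$, with $v_i\geq2/3$ on $C_i$ and $v_i\leq1/3$ outside $U_i$. Dividing the functions $(v_i-\frac12)_+$ by their sum gives $u$.
\end{proof}

\subsection{Surgery}

We keep $N$ fixed, and may assume $N\geq3$. Now $C$ denotes constants depending only on $N$, and $\eps$ is sufficiently small in terms of $N$.

Let $Q$ be a subcomplex of the standard simplex in $\mathbb R^N$. An \emph{$\eps$-pair} on a closed manifold $Y$ consists of a metric $g$ with $\lambda(g)\geq\frac12-\eps^2$ and a Lipschitz map $u:Y\to Q$ with $|du|\leq\eps$. A \emph{deformation} of it is a smooth path of metrics and a Lipschitz homotopy, through $C\eps$-pairs, in which the image of each $x\in Y$ stays in the smallest closed simplex containing $u(x)$. Deformations do not enlarge the sets $\{u_i>0\}$.

Fix a vertex $e_\tau$ of each simplex $\tau$. Fix also a smooth $\beta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$.

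\begin{lemma}\label{Lem: step}
Let $(g,u)$ be an $\eps$-pair on $Y$, where $2\leq\dim Y\leq4$ and $d=\dim Q\geq1$. There is a closed two-sided hypersurface $\Sigma$, each component of which is labelled by a $d$-simplex $\tau$ and carries a $C\eps$-pair with target $\partial\tau$, with the following property. Given a deformation $(\gamma_s,\theta_s)_{s\in[0,1]}$ of these pairs and $L\geq1/\eps$, the pair $(g,u)$ deforms to a pair $(g',u')$ such that:
\begin{enumerate}
\item $(Y,g')$ contains the product $(\Sigma,\gamma_1)\times[-L,L]$, and $u$ maps each component of it into the interior of its label $\tau$;
\item on this product, $u'(x,z)=(1-\beta(\eps z))\,e_\tau+\beta(\eps z)\,\theta_1(x)$;
\item elsewhere, $u'$ takes values in the skeleton $Q^{(d-1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use polar coordinates $(r,\theta)\in[0,1]\times\partial\tau$ about the barycenter of each $d$-simplex. On $Q^{(d-1)}$ put $r=1$ and $\theta=\mathrm{id}$. Choose a smooth $y:Y\to[0,1]$ with $|dy|\leq C\eps$, equal to $0$ where $r\circ u\leq1/3$ and to $1$ where $r\circ u\geq2/3$. Let $\Sigma$ be given by Lemma \ref{Lem: neck}, with the pair $(g|_\Sigma,\theta\circ u)$.

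Given $(\gamma_s,\theta_s)$, use Lemma \ref{Lem: neck} to create a neck $\Sigma\times[-L',L']$ with $L'\gg L$ and with $\delta$ small. A linear homotopy makes $u(x,z)=u(x)$ for $|z|\leq L'-1$.

Let $b:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. For $s\in[0,1]$, replace the metric on the neck by $\gamma_{sb(z/L')}+dz^2$, and replace the angular part of $u$ on $|z|\leq L'/2$ by $\theta_{sb(z/L')}$. The scalar curvature differs from that of the slices by $O(L'^{-2})$. Integrating slice by slice and using \eqref{Eq: IMS}, we see that these are $C\eps$-pairs if $L'$ is large.

Define $u'$ by (2) on $|z|\leq L$. Let it be $e_\tau$ on $Y_-\cup\{z\leq-L\}$, and the angular part of the current map on $Y_+\cup\{z\geq L\}$. The linear homotopy to $u'$ completes the deformation.
\end{proof}

\begin{lemma}\label{Lem: skeleton}
Every $\eps$-pair on a closed $n$-manifold, $1\leq n\leq4$, deforms to a pair with image in $Q^{(n-2)}$.
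\end{lemma}

\begin{proof}
A circle has $\lambda=0$, so for $n=1$ the manifold is empty. Let $n\geq2$ and $d=\dim Q\geq n-1$. By induction on $n$, we can apply Lemma \ref{Lem: step} with $\theta_1$ mapping into the $(n-3)$-skeleton. Then $u'$ maps into $Q^{(d-1)}$. Repeat this until the dimension is $n-2$.
\end{proof}

The last lemma provides the caps. It is essentially contained in \cite{BLM23,LM23}.

\begin{lemma}\label{Lem: cap}
Let $(\Sigma,\gamma)$ be closed, connected and oriented, with $0<c\leq\min\{1,\lambda(\gamma)\}$.
\begin{enumerate}
\item If $\dim\Sigma=2$, then $\Sigma=\Sph^2$, and $\gamma$ is joined through metrics with $\lambda\geq c$ to a round metric with $R\geq1$.
\item If $\dim\Sigma=3$, then $\gamma$ is joined in the same way to the boundary metric of a compact orbifold $Z$ with $R\geq1$ and a product collar. Here $Z$ is obtained from balls $D^4/G_i$ by attaching $1$-handles, and $\Sigma\times[0,1]$ is obtained from $Z\sqcup\bar Z$ by $0$-surgeries followed by $1$-surgeries.
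\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to find paths with $\lambda>0$, since we may begin by scaling $\gamma$ down.

(1) The test function $1$ and the Gauss--Bonnet theorem give $\Sigma=\Sph^2$. Write $\gamma=e^{2\phi}\gamma_{round}$. The form $\mathcal Q$ of $e^{2s\phi}\gamma_{round}$ is affine in $s$, so it is positive for $0\leq s\leq1$.

(2) Choose $f$ with $R_\gamma+2\Delta f-|df|^2>0$. The metric $e^{-2sf}\gamma$, with weight function $(1-2s)f$, has weighted scalar curvature
\[
e^{2sf}\big(R_\gamma+2\Delta f-(s^2+(1-s)^2)|df|^2\big)>0\qquad\text{for }0\leq s\leq\tfrac12.
\]
At $s=1/2$ it is a PSC metric. By the classification in dimension three, $\Sigma$ bounds an orbifold $Z$ of the stated form. Give the balls torpedo metrics. By \cite{Gaj87}, a PSC metric extends over the trace of a surgery of codimension three, as a product near the boundary. This gives the metric on $Z$. By \cite{Mar12}, any two PSC metrics on $\Sigma$ are isotopic through PSC metrics up to a diffeomorphism.

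Let $W$ be $Z$ with small balls about the centers of the $D^4/G_i$ removed. It is a cobordism from $\Sigma$ to $\bigsqcup\Sph^3/G_i$ with only $3$-handles. The $0$-surgeries joining corresponding centers turn $Z\sqcup\bar Z$ into $W\cup\bar W$. The product $W\times[0,1]$ is the trace of surgeries along $2$-spheres which turn $\Sigma\times[0,1]$ into $W\cup\bar W$. Their inverses are $1$-surgeries.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{Thm: main}]
By Proposition \ref{Prop: stretch} and Lemma \ref{Lem: skeleton}, for every small $\eps$ there is an $\eps$-pair on $M$ whose target is the $2$-skeleton $Q$ of the simplex, with $\{u_i>0\}\subset U_i$.

\emph{Step 1. Finding the spheres.} Apply Lemma \ref{Lem: step} with $d=2$. It gives a $3$-manifold $\Sigma$ whose components map to boundaries of triangles. Apply the lemma again to $\Sigma$, with $d=1$. The resulting surface carries a locally constant map, and Lemma \ref{Lem: cap} deforms it to a union of round spheres with $R\geq1$.

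So the pair on $\Sigma$ deforms to a pair containing disjoint round necks $\Sph^2\times[-3/\eps,3/\eps]$. On these necks the map depends only on the second coordinate. It takes values in vertices outside their middle thirds.

Use this deformation in the first application of the lemma. We obtain a $C\eps$-pair on $M$ containing disjoint products
\[
\Sph^2\times[-3/\eps,3/\eps]^2.
\]
Each product has a label $\tau$ and lies in $\bigcap_{i\in\tau}U_i$. On it, the map takes values in $\tau$ and depends only on the flat coordinates. Outside the subsets $\Sph^2\times(-1/\eps,1/\eps)^2$, the map takes values in $Q^{(1)}$.

\emph{Step 2. Surgery along the spheres.} In each product, replace $\Sph^2\times D^2_{2/\eps}$ by $D^3\times\Sph^1$. To define the metric, fix a rotationally symmetric annulus which is Euclidean near its outer circle, of radius $2$, and cylindrical near its inner circle. Scale it by $1/\eps$ and multiply it by the round $\Sph^2$. Then close it up with the product of a torpedo metric on $D^3$ and the inner circle. The new region has $R\geq1-C\eps^2$. Extend the map over it as a function of the $\Sph^1$ coordinate alone.

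Apply \eqref{Eq: IMS}, with cut-off functions varying between the radii $2/\eps$ and $3/\eps$. It shows that the new manifold $M'$ carries a $C\eps$-pair $(g',u')$ with target $Q^{(1)}$. The manifold $M$ is recovered from $M'$ by $1$-surgeries. The complement of the core circles in $M'$ is identified with the complement of the spheres in $M$, and this identification takes $\{u'_i>0\}$ into $U_i$. So the fundamental group of each component of $\{u_i'>0\}$ has finite image in $\Gamma$.

\emph{Step 3. Cutting along hypersurfaces.} Apply Lemma \ref{Lem: step} to $M'$ with $d=1$. The map on the resulting $3$-manifold $\Sigma'$ is locally constant, so we may use the deformation from Lemma \ref{Lem: cap}(2). We obtain a long product neck over $\Sigma'$. Each component $Y_a$ of its complement is mapped to a single vertex, and therefore lies in some $\{u_i'>0\}$.

Cut the neck in the middle and attach the caps $Z$ and $\bar Z$. This gives one closed orbifold $\mathcal O_a$ for each $Y_a$. By \eqref{Eq: IMS} it has $\lambda>0$. Its conformal Laplacian $-6\Delta+R$ is then positive, so $\mathcal O_a$ is PSC.

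Since $\pi_1(\partial Z)\to\pi_1^{orb}(Z)$ is onto, so is $\pi_1(Y_a)\to\pi_1^{orb}(\mathcal O_a)$. Hence $\pi_1^{orb}(\mathcal O_a)$ has finite image in $\Gamma$. By Lemma \ref{Lem: cap}, $M'$ is obtained from the $\mathcal O_a$ by $0$-surgeries followed by $1$-surgeries. By Step 2, the same holds for $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: stable}]
The kernel of $\pi_1^{orb}(\mathcal O_a)\to\Gamma$ has finite index, so it is finitely generated. Represent generators of all these kernels by $k$ disjoint circles avoiding the surgery regions. They also lie in $M$, where they are null-homotopic and hence isotopic to a trivial link. For suitable framings, surgery along them turns $M$ into $M\#k(\Sph^2\times\Sph^2)$. The same surgeries on the $\mathcal O_a$ preserve PSC \cite{GL80} and kill exactly the kernels.
\end{proof}

Finally we prove the sphere theorem.

\begin{proof}[Proof of Theorem \ref{Thm: sphere}]
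Let $M_0$ be the result of the $0$-surgeries in Theorem \ref{Thm: main}. By general position, the $1$-surgeries can be performed simultaneously along disjoint circles in $M_0$. Let $S=\bigcup S_i\subset M$ be the union of their belt spheres. Then $\pi_1(M\setminus S)=\pi_1(M_0)$.

The manifold $M_0$ is a graph of spaces whose vertex and edge groups have finite image in $\Gamma$. So $\pi_1(M_0)\to\Gamma$ factors through the fundamental group $G$ of a finite graph of finite subgroups of $\Gamma$. The group $G$ is virtually free, and it is free if $\Gamma$ is torsion-free.

Let $\mathcal A$ be a $\mathbb Q\Gamma$-module. Since $H^2(G;\mathcal A)=0$, every class in the image of the injection $H^2(\Gamma;\mathcal A)\to H^2(M;\mathcal A)$ vanishes on $M\setminus S$. Its Poincar\'e dual therefore comes from $H_2(S;\mathcal A)$. If every $S_i$ has finite order in $\pi_2(M)$, then $H_2(S;\mathcal A)\to H_2(M;\mathcal A)$ is zero. In that case $H^2(\Gamma;\mathcal A)=0$ for all $\mathcal A$, so $\Gamma$ has rational cohomological dimension at most one. A finitely generated group with this property is virtually free \cite{Dun79}. This proves (1).

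If $\Gamma$ is torsion-free, the same argument applies with $\mathcal A=\mathbb Z$. It shows that the dual class is an integral combination of the $[S_i]$. Joining parallel copies of the $S_i$ by tubes proves (2).
\end{proof}

\appendix
\section{The graph equation}\label{App}

\begin{proof}[Proof of Lemma \ref{Lem: graph}]
We use the continuity method with $ty$ in place of $y$, as for the regularized Jang equation \cite{SY81}. Since $F'>0$, the maximum principle gives uniqueness, the height bound and the invertibility of the linearization. It remains to bound the gradient.

For $\hat g=\chi^{-2}g$ and $\hat m=\chi^{-1}m$, the equation reads
\[
\Div_{\hat m}\hat X=\chi F(v-y),\qquad\hat X=\hat\nabla v/W,\qquad W=\sqrt{1+|dv|_{\hat g}^2}.
\]
On the graph of $v$ in $(Y,\hat g)\times\mathbb R$, with its weighted Laplacian $\mathcal L$, the Jacobi equation for vertical translation is
\[
\mathcal LW^{-1}+\big(|\mathrm{II}|^2+\Ric_{\hat m}(\hat X,\hat X)+\hat X(\chi F(v-y))\big)W^{-1}=0.
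\]
At a maximum of $W$ this bounds $\chi F'\,|dv|^2_{\hat g}/W$, and hence $W$. Existence now follows from the standard estimates \cite{GT}.

By continuity, it suffices to prove \eqref{Eq: gain} where $dv\neq0$, since it is trivial where $v$ is locally constant. There, let $n=1/|dv|$, $\nu=n\nabla v$ and $\mathsf H=\Div_m\nu$. Let $\mathrm{II}$ and $\nabla^T$ now refer to the level sets of $v$. The Gauss and Riccati equations give
\begin{equation}\label{Eq: slices}
R_{g,m}=\mathsf S-|\nabla^T\log n|^2-|\mathrm{II}|^2+\mathsf H^2-2\Div_m(\mathsf H\nu),
\end{equation}
where $\mathsf S$ is the weighted scalar curvature of the level set with weight function $f-\log n$. The term $\mathsf S$ depends only on $v$, $m$ and the metrics of the level sets. So it is the same for $g$ and $g'$, and so is the operator $\Div_m$.

Put $b=|X|$, $c=\sqrt{1-b^2}$ and $\Phi=\Div_mX=b\mathsf H+\nu b$. For $g'$ we have
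\[
n'^2=n^2+\chi^2,\qquad\nu'=c\nu,\qquad\mathrm{II}'=c\,\mathrm{II},\qquad \mathsf H'=c\mathsf H+\nu c.
\]
From $b^2+c^2=1$ we obtain
\[
\mathsf H\nu=\mathsf H'\nu'+\Phi X,\qquad \mathsf H'^2+\Phi^2=\mathsf H^2+(\nu b)^2+(\nu c)^2.
\]
Moreover $\nabla^T\log n'=c^2\nabla^T\log n+b^2\nabla^T\log\chi$. By convexity,
\[
|\nabla^T\log n'|^2\leq|\nabla^T\log n|^2+b^2|d\log\chi|^2.
\]
Subtracting the two versions of \eqref{Eq: slices} gives
\[
R_{g',m}-R_{g,m}\geq2\Div_m(\Phi X)-\Phi^2-b^2|d\log\chi|^2=\Phi^2+2X(\Phi)-b^2|d\log\chi|^2.
\]
Since $\Phi=F(v-y)$, this is \eqref{Eq: gain}.
\end{proof}

\begin{thebibliography}{OAI26b}

\bibitem[BLM23]{BLM23} R. H. Bamler, C. Li and C. Mantoulidis, \emph{Decomposing $4$-manifolds with positive scalar curvature}, Adv. Math. 430 (2023); arXiv:2206.09335.

\bibitem[CL24]{CL24} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).

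\bibitem[CLL23]{CLL23} O. Chodosh, C. Li and Y. Liokumovich, \emph{Classifying sufficiently connected PSC manifolds in $4$ and $5$ dimensions}, Geom. Topol. 27 (2023).

\bibitem[Dun79]{Dun79} M. J. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. 38 (1979).

\bibitem[Eic09]{Eic09} M. Eichmair, \emph{The Plateau problem for marginally outer trapped surfaces}, J. Differential Geom. 83 (2009).

\bibitem[Gaj87]{Gaj87} P. Gajer, \emph{Riemannian metrics of positive scalar curvature on compact manifolds with boundary}, Ann. Global Anal. Geom. 5 (1987).

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Gra20]{Gra20} M. Graf, \emph{Singularity theorems for $C^1$-Lorentzian metrics}, Comm. Math. Phys. 378 (2020).

\bibitem[Gro20]{Gro20} M. Gromov, \emph{No metrics with positive scalar curvatures on aspherical $5$-manifolds}, arXiv:2009.05332.

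\bibitem[Gro23]{Gro23} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, World Scientific, 2023.

\bibitem[GL80]{GL80} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem[GL83]{GL83} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).

\bibitem[HZ23]{HZ23} S. He and J. Zhu, \emph{A note on rational homology vanishing theorem for hypersurfaces in aspherical manifolds}, arXiv:2311.14008.

\bibitem[LM23]{LM23} C. Li and C. Mantoulidis, \emph{Metrics with $\lambda_1(-\Delta+kR)\geq0$ and flexibility in the Riemannian Penrose inequality}, Comm. Math. Phys. 401 (2023).

\bibitem[Mar12]{Mar12} F. C. Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. 176 (2012).

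\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, September 2026, github.com/openai/math.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, September 2026, github.com/openai/math.

\bibitem[Per02]{Per02} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Per03]{Per03} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem[SY79]{SY79} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).

\bibitem[SY81]{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981).

\bibitem[Shi89]{Shi89} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

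\bibitem[Sim02]{Sim02} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).

\end{thebibliography}

\end{document}
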